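# Local mixing on amenable and nilpotent covers of finite-volume hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** W. Pan proved that the geodesic flow on a $\mathbb Z^d$-cover of a cusped hyperbolic surface is locally mixing. We prove that a regular cover of a finite-volume hyperbolic manifold of any dimension is locally mixing if and only if its deck group is amenable. For every virtually nilpotent deck group, with or without cusps, we determine the exact rate and its constant. These are the only covers for which the rate is polynomial.

## 1. Introduction

Let $n\ge2$, $\rho=(n-1)/2$ and $G=\mathrm{SO}^\circ(n,1)$. Let $K$ be the stabilizer of $o\in\mathbb H^n$ and put $|g|=d(o,go)$. Let $(a_t)$ be the one-parameter subgroup inducing the geodesic flow, and $K_0$ its centralizer in $K$.

Let $\Gamma_0<G$ be a torsion-free lattice and $\Gamma\lhd\Gamma_0$, with $Q=\Gamma_0/\Gamma$ infinite. Put
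$$M_0=\Gamma_0\backslash\mathbb H^n,\qquad M=\Gamma\backslash\mathbb H^n,\qquad V=\operatorname{vol}M_0 .$$
Let $m$ be the invariant measure on $\Gamma\backslash G$ projecting to the volume of $M$, and write $(g\psi)(x)=\psi(xg)$. Functions on $M$ and on $T^1M$ are regarded as $K$-invariant and $K_0$-invariant functions on $\Gamma\backslash G$.

Following [OP], the geodesic flow is *locally mixing with rate* $\alpha(t)>0$ if
$$\lim_{t\to+\infty}\frac{\langle a_t\psi,\psi'\rangle}{\alpha(t)}=m(\psi)m(\psi')\qquad\text{for all }\psi,\psi'\in C_c(T^1M).$$
This determines $\alpha$ up to asymptotic equivalence.

### Previous results

Oh and Pan [OP] proved local mixing with rate $ct^{-d/2}$ for $Q=\mathbb Z^d$ and $M_0$ compact. Pan [P] proved it for $Q=\mathbb Z^d$ and $M_0$ a cusped surface. There the rate is $ct^{-p-h/2}$, where $p$ is the rank of the subgroup generated by the cusps and $h=d-p$. For abelian covers of a compact base, full asymptotic expansions are known [DNP, CLM].

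For nonabelian groups, the closest results I know are these.

* Gomez and Terhesiu [GT1] prove ratio limit theorems for group extensions of Gibbs–Markov maps, under a hypothesis that they verify for finite and certain abelian groups. They study dihedral extensions in [GT2].
* Boulanger [B] shows, for $n=3$, that the on-diagonal orbit count is asymptotic to the heat kernel times the volume of a ball, provided the heat kernel has a polynomial lower bound.
* Katsuda [K] obtains heat kernel and closed geodesic asymptotics for nilpotent covers of compact bases.

The random walk counterparts of our theorems are in [Av, Al, CKSWZ].

### New results

**Theorem A.** *The geodesic flow on $T^1M$ is locally mixing if and only if $Q$ is amenable. In that case, for all $\psi,\psi'\in C_c(\Gamma\backslash G)$,*
$$\lim_{|g|\to\infty}\frac{\langle g\psi,\psi'\rangle}{\alpha(|g|)}=m(\psi)m(\psi'), \tag{1.1}$$
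*and for all $x,y\in\mathbb H^n$,*
$$\#\{\gamma\in\Gamma:d(x,\gamma y)\le T\}\sim\alpha(T)\operatorname{vol}B(o,T). \tag{1.2}$$

In particular, (1.1) covers the frame flow and the horocycle flow.

**Theorem B.** *If $Q$ is virtually nilpotent, then*
$$\alpha(t)\sim c\,t^{-D/2}(\log t)^{-D'/2},\qquad c=\frac{(n-1)^{D/2}\,2^{D'/2}\,\kappa(0)}{V}>0,$$
*where $D$, $D'$ and $\kappa$ are defined below, and $D'=0$ unless $n=3$. If $Q$ is amenable but not virtually nilpotent, then $\alpha(t)=O(t^{-A})$ for every $A$.*

To my knowledge, the criterion in Theorem A and the local mixing asymptotics for nonabelian nilpotent covers are new, even for surfaces. No error term is claimed.

### The constants

Replacing $\Gamma_0$ by a finite-index subgroup containing $\Gamma$ changes neither $M$ nor $m$. We do so to make $Q$ torsion-free nilpotent; $V$ in Theorem B refers to this base. Then $Q$ is a lattice in a simply connected nilpotent Lie group $N$, with Lie algebra $\mathfrak n$.

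Write the cusps of $M_0$ as disjoint sets $\Lambda_j\backslash(\mathbb R^{n-1}\times[1,\infty))$, with upper half-space coordinates $(x,y)$. If $n\le3$, then $\Lambda_j$ is a lattice of translations, of covolume $v_j$. The map $\Lambda_j\to Q$ then has the form $x\mapsto\exp P_jx$, where $P_j:\mathbb R^{n-1}\to\mathfrak n$ is linear with abelian image. Put $\mathfrak p=\sum_j\operatorname{im}P_j$. **If $n\ge4$, put $\mathfrak p=0$ and omit every term involving the $P_j$.**

For $0<\varepsilon\le1/3$, let
$$\varepsilon'=\varepsilon^2\quad(n=2),\qquad \varepsilon'=\varepsilon|\log\varepsilon|^{-1/2}\quad(n=3),\qquad\varepsilon'=\varepsilon\quad(n\ge4).$$
A *weight* is a function $w(\varepsilon)=\varepsilon^a\varepsilon'^b$, with integers $a,b\ge0$ not both zero. Weights are totally ordered by their size as $\varepsilon\to0$. An iterated bracket with $a$ entries in $\mathfrak n$ and $b$ entries in $\mathfrak p$ is given weight $\varepsilon^a\varepsilon'^b$.

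Let $\mathfrak n_w$ and $\mathfrak n_w^+$ be the spans of the brackets of weight $O(w)$ and $o(w)$ respectively. Define a graded Lie algebra and two integers by
$$\mathfrak g_w=\mathfrak n_w/\mathfrak n_w^+,\qquad \mathfrak g=\bigoplus_w\mathfrak g_w,\qquad J(\varepsilon):=\prod_w w(\varepsilon)^{\dim\mathfrak g_w}=\varepsilon^{D}|\log\varepsilon|^{-D'/2}.$$
Choose complements to identify $\mathfrak n$ and $\mathfrak g$ as vector spaces, and normalize Lebesgue measure so that $Q$ has covolume one. Regard $\mathfrak g$ as a group by the Campbell–Hausdorff formula, and its elements as left-invariant vector fields.

The projection $\mathrm{pr}:\mathfrak n\to\mathfrak g_\varepsilon=\mathfrak n/([\mathfrak n,\mathfrak n]+\mathfrak p)$ induces a homomorphism $\mathrm{pr}:Q\to\mathfrak g_\varepsilon$. This is the period map of an $L^2$ harmonic form $\omega$ on $M_0$ (see §5). Write $\omega=\sum_i\omega_iX_i$, with $X_i\in\mathfrak g_\varepsilon$ and with real forms $\omega_i$ orthonormal in $L^2(M_0)$.

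Let $Y_{j,l}\in\mathfrak g_{\varepsilon'}$ be the class of $P_je_l$, where $(e_l)$ is the standard basis of $\mathbb R^{n-1}$. Put $S_j=-\sum_lY_{j,l}^2$ and
$$L=\frac1V\Big(-\sum_iX_i^2+\sum_jv_jS_j^{\rho}\Big),$$
a sum of quadratic forms on $L^2(\mathfrak g)$. We shall show that $e^{-L}$ is convolution with a continuous function. This function is $\kappa$.

### Examples

1. For $n=2$ and $Q=\mathbb Z^d$, we have $D=h+2p$, which recovers Pan's theorem.
2. For $n=3$ and $Q=\mathbb Z^d$, the rate is $ct^{-d/2}(\log t)^{-p/2}$. Compare Epstein's count of closed geodesics [E].
3. For every once-punctured hyperbolic torus, the Heisenberg cover $\Gamma=[\Gamma_0,[\Gamma_0,\Gamma_0]]$ has $\alpha(t)\sim\pi/(24t^2)$. This is computed in §6.
4. For the thrice-punctured sphere, the same construction gives the same deck group. The weights are now $\varepsilon^2,\varepsilon^2,\varepsilon^4$, so the rate is $ct^{-4}$.

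### Method

Theorem A combines a von Neumann trace estimate with a uniqueness lemma for horospherically invariant measures. The comparison of spherical means with the heat semigroup appears in [B].

For Theorem B, weighted filtrations and pseudo-Poincaré inequalities are ideas from [SZ]. Approximate dilations, and the scheme "scaling limit plus regularity gives a local limit", follow [CKSWZ]. The scaling limit is proved by Mosco's variational method [M]. We prove the versions we need.

## 2. The bottom of the spectrum

Here $Q$ is arbitrary. Functions are real-valued, and $Q$ acts by $(q\phi)(z)=\phi(q^{-1}z)$.

Let $B_j$ be a bounded convex fundamental polytope for $\Lambda_j$ in $\mathbb R^{n-1}$. Choose a fundamental domain $F\subset M$ for $Q$ consisting of a relatively compact set and the images of the sets $B_j\times[1,\infty)$. Put $\chi=V^{-1/2}1_F$. The functions $q\chi$ are orthonormal.

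For every sufficiently large, connected, relatively compact smooth domain $W\subset M$,
$$\int_{F\cup W}|u-u_W|^2\le C_W\int_{F\cup W}|\nabla u|^2, \tag{2.1}$$
where $u_W$ is the mean on $W$. On $W$ this is the usual Poincaré inequality. In a cusp, use the Poincaré inequality on $B_j$ to replace $u$ by its horizontal mean $\tilde u(y)$. Then apply Hardy's inequality
$$\int_1^\infty|\tilde u(y)-\tilde u(1)|^2y^{-n}dy\le\rho^{-2}\int_1^\infty|\tilde u'|^2y^{2-n}dy,$$
and bound $\tilde u(1)-u_W$ by the trace inequality on $W$.

The translates of $F\cup W$ have bounded overlap. Summing (2.1) over them gives
$$\|u\|^2-\sum_q\langle u,q\chi\rangle^2\le C_0\|\nabla u\|^2\qquad(u\in H^1(M)). \tag{2.2}$$

For $\phi\in L^2(M)$, let $\mathcal N(\phi)\in[0,\infty]$ be the least constant such that
$$\sum_q\langle u,q\phi\rangle^2\le\mathcal N(\phi)^2\|\nabla u\|^2\qquad(u\in H^1(M)).$$
This is a $Q$-invariant extended seminorm. By (2.1), it is finite if $\int\phi=0$ and $\phi$ is supported in some $F\cup W$. Put
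$$\ell(q)=\mathcal N(q\chi-\chi).$$
Then $\ell$ is symmetric and subadditive. It is finite, as one sees by comparing both $\chi$ and $q\chi$ with a compactly supported function of integral $\sqrt V$.

Let $E$ be the spectral resolution of the Laplacian $\Delta\ge0$ on $M$. Put
$$\mu_{\phi,\phi'}=\langle E(\cdot)\phi,\phi'\rangle,\qquad\mu_\phi=\mu_{\phi,\phi},\qquad\sigma=\mu_\chi.$$
For $\lambda\le\rho^2$, let $s(\lambda)$ be the smaller root of $s(2\rho-s)=\lambda$. Fix $\lambda_*>0$ with $C_0\lambda_*\le\frac12$ and $s(\lambda_*)\le\frac14$.

**Lemma 2.1.** *On $[0,\lambda_*]$, the measure $\sigma$ has the same null sets as $E$, and*
$$d\mu_\phi\le2\mathcal N(\phi)^2\lambda\,d\sigma \tag{2.3}$$
*whenever $\mathcal N(\phi)<\infty$. For $\phi,\phi'\in C_c(M)$, on the same interval,*
$$d\mu_{\phi,\phi'}=\big(V^{-1}m(\phi)m(\phi')+O(\sqrt\lambda)\big)\,d\sigma. \tag{2.4}$$

*Proof.* Let $(b_i)$ be an orthonormal basis of $L^2(F)$ and put $\mu=\sum_i\mu_{b_i}$. The functions $qb_i$ form an orthonormal basis of $L^2(M)$, and $E$ commutes with $Q$. Hence $\mu$ and $E$ have the same null sets. For Borel $I\subset[0,\lambda_*]$, Parseval's identity gives
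$$\mu_\phi(I)=\sum_i\sum_q\langle E(I)b_i,q\phi\rangle^2 .$$
Since $\|\nabla E(I)b_i\|^2=\int_I\lambda\,d\mu_{b_i}$, the right side is at most $\mathcal N(\phi)^2\int_I\lambda\,d\mu$. For $\phi=\chi$, the same identity and (2.2) give $\mu(I)/2\le\sigma(I)\le\mu(I)$. This proves the first two assertions.

For (2.4), write $\phi=V^{-1/2}m(\phi)\chi+\phi^\circ$, so that $\mathcal N(\phi^\circ)<\infty$. Do the same for $\phi'$, and apply (2.3) and Cauchy–Schwarz. ∎

**Lemma 2.2.** *$0\in\operatorname{spec}\Delta$ if and only if $Q$ is amenable.*

*Proof.* Amenable coverings of complete manifolds preserve the bottom of the spectrum (Brooks; see [BMP] for this generality). That bottom is $0$ on $M_0$.

Conversely, suppose $\|u_k\|=1$ and $\|\nabla u_k\|\to0$. The vectors $(\langle u_k,q\chi\rangle)_q\in\ell^2(Q)$ have norms tending to $1$, by (2.2). Right translation by $q'$ moves them by at most $\ell(q')\|\nabla u_k\|$. They are therefore almost invariant, so $Q$ is amenable. ∎

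Put $k_t(q)=\langle e^{-t\Delta}\chi,q\chi\rangle$. Then $k_t\ge0$ and $\sum_qk_t(q)\le1$. Also
$$k_t(e)-k_t(q)=\tfrac12\int e^{-t\lambda}d\mu_{q\chi-\chi}.$$
Using (2.3) and $\lambda e^{-t\lambda}\le t^{-1}e^{-t\lambda/2}$, we obtain
$$0\le k_t(e)-k_t(q)\le\frac{\ell(q)^2}{t}\,k_{t/2}(e)+e^{-\lambda_*t}. \tag{2.5}$$

## 3. Proof of Theorem A

### Step 1. Functions on $M$

For $\phi,\phi'\in L^2(M)$ we have the standard formula
$$\langle g\phi,\phi'\rangle=\int\Phi_\lambda(|g|)\,d\mu_{\phi,\phi'},\qquad\Phi_\lambda(t)=\int_{S^{n-1}}(\cosh t+\zeta_1\sinh t)^{-s}d\zeta,$$
where $\lambda=s(2\rho-s)$ and $d\zeta$ is the uniform probability measure.

The variable $r=(1+\zeta_1)/2$ has density proportional to $(r(1-r))^{\rho-1}$. For $t\ge0$ we have $re^t\le\cosh t+\zeta_1\sinh t\le e^t$. Hence, uniformly in $t\ge0$,
$$\Phi_\lambda(t)=e^{-st}(1+O(s))\qquad(0\le s\le\tfrac14). \tag{3.1}$$
As a function of real $s$, the spherical function is convex and symmetric about $\rho$. Its modulus on $\operatorname{Re}s=\rho$ is at most its value at $\rho$. Thus $|\Phi_\lambda|\le\Phi_{\lambda_*}$ for $\lambda\ge\lambda_*$.

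If $Q$ is nonamenable, we may take $\lambda_*$ below the spectrum, so $\langle a_t\phi,\phi\rangle$ decays exponentially. Take $\phi\in C_c(M)$ with $m(\phi)=1$. Local mixing for the pairs $(\phi,\phi)$ and $(a_1\phi,\phi)$ would give $\alpha(t)\sim\langle a_t\phi,\phi\rangle$ and $\alpha(t+1)/\alpha(t)\to1$, a contradiction.

Now assume $Q$ is amenable, and define
$$\alpha(t)=\frac1V\int_{[0,\lambda_*]}e^{-ts(\lambda)}d\sigma(\lambda). \tag{3.2}$$
By Lemmas 2.1 and 2.2, $0\in\operatorname{supp}\sigma$. So the probability measures $e^{-ts}d\sigma/(V\alpha(t))$ on $[0,\lambda_*]$ concentrate at $0$. It follows that $\alpha(t+\tau)/\alpha(t)\to1$ locally uniformly in $\tau$, and that every exponentially decaying term is $o(\alpha(t))$.

Equations (2.4) and (3.1) now give (1.1) for $\phi,\phi'\in C_c(M)$. Since $|g'^{-1}a_tg|=|t|+O(1)$, we get
$$\frac{\langle a_tg\phi,g'\phi'\rangle}{\alpha(|t|)}\to m(\phi)m(\phi')\qquad(t\to\pm\infty), \tag{3.3}$$
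uniformly for $g,g'$ in compact sets.

Dominating by functions in $C_c(M)$ also gives the following bound. If $\psi,\psi'$ are supported in a compact set $\Omega\subset\Gamma\backslash G$, then
$$|\langle a_t\psi,\psi'\rangle|\le C_\Omega\,\alpha(|t|)\,\|\psi\|_\infty\|\psi'\|_\infty. \tag{3.4}$$

### Step 2. A uniqueness lemma

**Lemma 3.1.** *Let $U$ be either horospherical subgroup of $(a_t)$. Let $\nu$ be a positive $K_0U$-invariant Radon measure on $\Gamma\backslash G$. If $\nu(g\phi)=c\,m(\phi)$ for all $g\in G$ and $\phi\in C_c(M)$, then $\nu=c\,m$.*

*Proof.* The group $K_0U$ is the stabilizer of a vector $v_0$ in the forward light cone $\mathcal C\subset\mathbb R^{1,n}$. Fix $\psi\in C_c(\Gamma\backslash G)$ and define a continuous function on $\mathcal C$ by
$$f(g^{-1}v_0)=\nu(g\psi)-c\,m(\psi).$$
It is bounded, because $|\psi|$ is dominated by an element of $C_c(M)$.

Apply the hypothesis to the $K$-averages of the translates of $\psi$. This gives
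$$\int_{S^{n-1}}f\big(R\,g(1,\zeta)\big)\,d\zeta=0\qquad(R>0,\ g\in G).$$
Replace $g$ by $ga_T$, take $R=e^{-T}$, and let $T\to\infty$. We have $e^{-T}a_T(1,\zeta)\to\frac{1+\zeta_1}2(1,e_1)$, so dominated convergence yields
$$\int_0^1f(rv)(r(1-r))^{\rho-1}dr=0\qquad(v\in\mathcal C).$$
Rescaling $v$, we find
$$\int_0^Rf(rv)r^{\rho-1}(R-r)^{\rho-1}dr=0\qquad(R>0).$$
This is a convolution on the half-line, and the Laplace transform of $r^{\rho-1}$ does not vanish. Hence $f=0$. ∎

### Step 3. Functions on $T^1M$

Fix $0\le\psi'\in C_c(T^1M)$ and consider the positive measures
$$\nu_t(\psi)=\langle a_t\psi,\psi'\rangle/\alpha(|t|)$$
as $t\to+\infty$, or as $t\to-\infty$. They are $K_0$-invariant, and by (3.4) they are relatively compact in the vague topology.

If $a_tua_{-t}\to e$, then (3.4) and uniform continuity give
$$\langle a_tu\psi,\psi'\rangle=\langle a_t\psi,a_tu^{-1}a_{-t}\psi'\rangle=\langle a_t\psi,\psi'\rangle+o(\alpha(|t|)).$$
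So every limit measure is invariant under a horospherical subgroup. By Lemma 3.1, if $\nu_t(\psi)\to m(\psi)m(\psi')$ for all $\psi=g\phi$ with $\phi\in C_c(M)$, then the same holds for all $\psi\in C_c(\Gamma\backslash G)$.

We apply this twice. First let $\psi'$ be the $K_0$-average of $g'\phi'$, where $0\le\phi'\in C_c(M)$. The hypothesis holds by (3.3). Since $K_0$ commutes with $a_t$, we obtain local mixing for all pairs $(\psi,g'\phi')$ with $\psi\in C_c(T^1M)$.

Next exchange the two functions and reverse time. The preceding conclusion is exactly the hypothesis needed, and we obtain local mixing on $T^1M$.

### Step 4. Frames

For $n=2$ we have $T^1M=\Gamma\backslash G$, so let $n\ge3$. By (3.4) it suffices to treat $K$-finite functions. Subtract their $K_0$-averages; the cross terms vanish. It remains to show that $\langle a_t\psi,\psi'\rangle$ decays exponentially when $\psi,\psi'$ are $K$-finite with zero $K_0$-average.

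Let $\mathcal H'$ be the closed $G$-span of $E([0,\lambda_*])L^2(M)$. The $K$-fixed vectors of its orthogonal complement have spectrum in $[\lambda_*,\infty)$. So the complement has no almost invariant vectors, and its $K$-finite matrix coefficients decay exponentially [Co; KS, §3].

The space $\mathcal H'$ is a direct integral of spherical complementary series $\pi_s$ with $0<s\le\frac14$. In the standard model on $S^{n-1}$,
$$\pi_s(a_t)v(\zeta)=\beta^{-s}\,v(a_{-t}\zeta),\qquad\beta=\cosh t-\zeta_1\sinh t.$$
On spherical harmonics of degree $l$, the invariant inner product is the $L^2$ product multiplied by
$$c_l(s)=\prod_{i=0}^{l-1}\frac{n-1-s+i}{s+i}.$$

Let $v,v'$ have degrees $l,l'$ and zero $K_0$-average. Then $l,l'\ge1$, so $c_l\asymp c_{l'}$ uniformly in $s$. Moreover $v$ vanishes at $\pm e_1$, and $a_{-t}$ divides $(\zeta_2,\dots,\zeta_n)$ by $\beta$. Hence
$$|\pi_s(a_t)v|\le C_l\|v\|_{L^2}\,\beta^{-s}\min(1,\beta^{-1})\le C_l\|v\|_{L^2}\,\beta^{-1/4}.$$
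Integrating against $v'$ and using (3.1) gives
$$|\langle\pi_s(a_t)v,v'\rangle_s|\le C_{l,l'}e^{-t/4}\|v\|_s\|v'\|_s,$$
uniformly in $s$. Integration over $s$ gives the required decay.

### Step 5. Conclusion

By (3.4), the convergence is uniform over the compact families $K\psi$ and $K\psi'$. Writing $g=ka_tk'$ proves (1.1).

For (1.2), let $\phi,\phi'\in C_c(M)$ be probability densities supported within $\eta$ of the images of $x,y$. By unfolding,
$$\int_{B(o,T)}\langle a_{d(o,z)}\phi,\phi'\rangle\,dz$$
lies between the orbit counts at radii $T-2\eta$ and $T+2\eta$. It is asymptotic to $\alpha(T)\operatorname{vol}B(o,T)$, because $\alpha(t+\tau)/\alpha(t)\to1$ and volume grows exponentially. Let $\eta\to0$. ∎

## 4. A pseudo-Poincaré inequality

In §§4–5, $Q$ is torsion-free nilpotent. Fix a Euclidean norm on $\mathfrak g$ making the spaces $\mathfrak g_w$ orthogonal. Let $\delta_\varepsilon$ be the linear map multiplying $\mathfrak g_w$ by $w(\varepsilon)$. Its determinant is $J(\varepsilon)$. For $q\in N$, write $\delta_\varepsilon q$ for $\delta_\varepsilon\log q$.

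Transport the group law of $N$ by $\delta_\varepsilon$ to a law $*_\varepsilon$ on $\mathfrak g$. Since $[\mathfrak n_w,\mathfrak n_{w'}]\subset\mathfrak n_{ww'}$, the coefficients of this polynomial law converge as $\varepsilon\to0$ to those of the graded law. Lebesgue measure is a Haar measure for all these laws.

Call the elements of a finite generating set of $Q$ *letters of weight $\varepsilon$*. If $n\le3$, call the images of a basis of each $\Lambda_j$ *letters of weight $\varepsilon'$*.

**Lemma 4.1.** *If $p$ is a letter of weight $w$ and $|k|\le1/w(\varepsilon)$, then $\ell(p^k)\le C/\varepsilon$ and $\|\delta_\varepsilon p^k\|\le C$.*

*Proof.* The second bound holds because $\log p\in\mathfrak n_w$. For generators, the first follows from subadditivity.

Let $p$ be the image of $\tau\in\Lambda_j$. By density, it suffices to test $\mathcal N$ on $u\in C_c^\infty(M)$ with $\|\nabla u\|\le1$. Define the $\ell^2(Q)$-valued function $U(x,y)=(u(q\cdot(x,y)))_q$. The norm of its Euclidean gradient is $\Lambda_j$-periodic, and
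$$\int_1^\infty\!\!\int_{B_j}\|\nabla U\|^2y^{2-n}\,dx\,dy\le1.$$
Put $A_k(y)=\int_{B_j}U(x+k\tau,y)\,dx$ and $Y=\varepsilon^{-1/\rho}$. By Cauchy–Schwarz,
$$\|A_k(y)-A_k(y')\|\le CY^\rho=C/\varepsilon\qquad(y,y'\in[1,Y]).$$

Choose $y\in[1,Y]$ with $\int_{B_j}\|\nabla U(x,y)\|^2dx\le\big(\int_1^Yr^{2-n}dr\big)^{-1}$. Integrating along horizontal segments and using periodicity, we get
$$\|A_k(y)-A_0(y)\|\le C|k|\Big(\int_1^Yr^{2-n}dr\Big)^{-1/2}\le C/\varepsilon.$$
The last inequality follows from the definition of $\varepsilon'$, for both $n=2$ and $n=3$.

Thus $\|A_k(y')-A_0(y')\|\le C/\varepsilon$ for all $y'\in[1,2]$. Averaging over $y'$ gives $\mathcal N(p^k\phi-\phi)\le C/\varepsilon$, where $\phi$ is the density on $M$ of normalized Euclidean measure on $B_j\times[1,2]$. Since $\mathcal N(\chi-\sqrt V\phi)<\infty$, the lemma follows. ∎

**Proposition 4.2.** *If $q\in Q$ and $\|\delta_\varepsilon q\|\le1$, then $\ell(q)\le C/\varepsilon$.*

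*Proof.* Let $Q_w=Q\cap\exp\mathfrak n_w$. We prove that for every $A$ there is $C_A$ such that
$$q\in Q_w,\quad\|\delta_\varepsilon q\|\le A\quad\Longrightarrow\quad\ell(q)\le C_A/\varepsilon.$$
We induct through the finitely many distinct subgroups $Q_w$, starting from the trivial one.

The class of $\log q$ defines a homomorphism $q\mapsto\bar q$ from $Q_w$ to $\mathfrak g_w$. Its image is a lattice, since the filtration is rational. The classes of the iterated commutators of letters of total weight $w$ span $\mathfrak g_w$. Choose a basis $\bar c_i$ among them. For $q$ as above,
$$\bar q=\bar b+\sum_im_i\bar c_i,$$
where $b$ lies in a fixed finite subset of $Q_w$ and the integers $m_i$ are $O_A(1/w(\varepsilon))$.

Suppose $c_i$ is a commutator of letters $p_1,\dots,p_r$, of weights $w_1,\dots,w_r$. Put $R_l=\lfloor1/w_l(\varepsilon)\rfloor$, so that $|m_i|=O_A(R_1\cdots R_r)$. Expansion in the mixed radix $(R_l)$ writes $m_i$ as a sum of $O_A(1)$ products $k_1\cdots k_r$ with $|k_l|\le R_l$. The corresponding commutator of $p_1^{k_1},\dots,p_r^{k_r}$ lies in $Q_w$ and has class $k_1\cdots k_r\,\bar c_i$.

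Hence there is $q'\in Q_w$ with $\bar q'=\bar q$ which is a product of $b$ and $O_A(1)$ powers of the kind in Lemma 4.1. So $\ell(q')=O_A(1/\varepsilon)$. The laws $*_\varepsilon$ have bounded coefficients, so $\|\delta_\varepsilon(q'^{-1}q)\|=O_A(1)$. Apply the induction hypothesis to $q'^{-1}q\in\exp\mathfrak n_w^+$. ∎

## 5. The scaling limit

Let $H=L^2(\mathfrak g)$ and $\mathcal D=C_c^\infty(\mathfrak g)$. Define a unitary representation of $N$ by
$$\pi_\varepsilon(q)f(x)=f(x*_\varepsilon\delta_\varepsilon q).$$
As $\varepsilon\to0$, we have $\pi_\varepsilon(q)\to1$ strongly. For $f\in\mathcal D$ and $Z\in\mathfrak n$,
$$\varepsilon^{-1}d\pi_\varepsilon(Z)f\to\mathrm{pr}(Z)f,\qquad\varepsilon^{-1}(\pi_\varepsilon(q)-1)f\to\mathrm{pr}(q)f\quad\text{in }H. \tag{5.1}$$

**Proposition 5.1.** *For $f\in C_c(\mathfrak g)$ and $\varepsilon=t^{-1/2}$,*
$$\sum_qk_t(q)\langle\pi_\varepsilon(q)f,f\rangle\longrightarrow\langle e^{-L}f,f\rangle\qquad(t\to\infty).$$

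The proof occupies the rest of this section.

### The quadratic forms

Let $\mathcal H_\varepsilon$ be the Hilbert space of maps $u:M\to H$ with $u(qz)=\pi_\varepsilon(q)u(z)$. Set
$$\|u\|^2=\frac1V\int_F\|u(z)\|^2,\qquad\bar u=\frac1V\int_Fu,\qquad\mathcal E_\varepsilon(u)=\frac1{V\varepsilon^2}\int_F\|du\|^2.$$
Let $L_\varepsilon$ be the self-adjoint operator of $\mathcal E_\varepsilon$. For $f\in H$, let $\iota f\in\mathcal H_\varepsilon$ be the map equal to $f$ on $F$.

The form of $L$, on its maximal domain, is
$$\mathcal E(f)=\frac1V\Big(\sum_i\|X_if\|^2+\sum_jv_j\|S_j^{\rho/2}f\|^2\Big).$$
The space $\mathcal D$ is a core for $\mathcal E$. To see this, multiply by cutoffs tending to $1$ whose left-invariant gradients tend uniformly to $0$, and then mollify by left convolution. For $n=2$, the cutoff step follows by dominated convergence from
$$\|S_j^{1/4}f\|^2=\frac1{2\pi}\int_{\mathbb R}\|f(\,\cdot\,\exp\tau Y_{j,1})-f\|^2\frac{d\tau}{\tau^2}.$$

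For fixed $j$ the fields $Y_{j,l}$ commute, so $S_j$ has constant coefficients in suitable Malcev coordinates. Hence $\mathcal D$ is also an operator core for $S_j$, and therefore for $S_j^\rho$.

### The harmonic form

Since $N$ is contractible, there is a smooth map $\Psi:M\to N$ with $\Psi(qz)=q\Psi(z)$, and we may prescribe it in the cusps for large $y$. If $n\le3$, take $\Psi(x,y)=\exp P_jx$ there. If $n\ge4$, take $\Psi$ independent of $y$ there.

The form $\Theta=\Psi^{-1}d\Psi$ descends to $M_0$, and $\theta=\mathrm{pr}\,\Theta$ is closed with period map $\mathrm{pr}$. If $n\le3$, then $\theta$ has compact support. If $n\ge4$, then $|\Theta|=O(y)$, so $\Theta\in L^2$.

The space $dC_c^\infty(M_0)$ is dense in the closed space of exact $L^2$ forms. Indeed, truncations of a primitive lie in $H^1(M_0)$ because the volume is finite, and $C_c^\infty$ is dense in $H^1$ by completeness.

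Let $\omega$ be the component of $\theta$ orthogonal to the exact $L^2$ forms. This is the form used in §1. Replacing $\Psi$ by $\Psi\exp\xi$, with $\xi\in C_c^\infty(M_0,\mathfrak n)$, adds $d(\mathrm{pr}\,\xi)$ to $\theta$. We may therefore take $\theta$ arbitrarily close to $\omega$ in $L^2$.

### Harmonic extension into a cusp ($n\le3$)

Fix a cusp $j$ and $R\ge2$, and let $C_j(R)$ be its part $y\ge R$. With $K_\rho$ the modified Bessel function, put
$$r_\xi(y)=\frac{y^\rho K_\rho(\xi y)}{R^\rho K_\rho(\xi R)}\quad(\xi>0),\qquad r_0=1.$$
Then $0<r_\xi\le1$ on $[R,\infty)$, and $(y^{2-n}r_\xi')'=\xi^2y^{2-n}r_\xi$. Its energy is
$$b(\xi):=\int_R^\infty(r_\xi'^2+\xi^2r_\xi^2)\,y^{2-n}dy=-R^{2-n}r_\xi'(R)=R^{2-n}\xi\,\frac{K_{\rho-1}(\xi R)}{K_\rho(\xi R)}.$$
For $n=2$, $b(\xi)=\xi$. For $n=3$, $b(\xi)\sim\xi^2|\log\xi|$ as $\xi\to0$, and $b(\xi)\le C\xi^2\log(2+1/\xi)$ for all $\xi>0$. In both cases,
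$$\frac{\varepsilon^{-2}b(\varepsilon'\xi)}{(1+\xi^2)^2}\to\frac{\xi^{2\rho}}{(1+\xi^2)^2}\quad\text{uniformly on }[0,\infty). \tag{5.2}$$

Let $T_\varepsilon=\big(-\sum_ld\pi_\varepsilon(P_je_l)^2\big)^{1/2}$. The unitary groups $x\mapsto\pi_\varepsilon(\exp(P_jx/\varepsilon'))$ converge strongly to the group generated by the $Y_{j,l}$. Thus $(T_\varepsilon/\varepsilon')^2\to S_j$ in the strong resolvent sense. For $f\in\mathcal D$, convergence of the coefficients also gives $(1+(T_\varepsilon/\varepsilon')^2)^2f\to(1+S_j)^2f$. With (5.2), these facts imply
$$\varepsilon^{-2}b(T_\varepsilon)f\to S_j^\rho f\qquad(f\in\mathcal D). \tag{5.3}$$

For $f\in\mathcal D$, the map
$$h_\varepsilon f(x,y)=\pi_\varepsilon(\exp P_jx)\,r_{T_\varepsilon}(y)f$$
is equivariant, harmonic and of finite energy on $C_j(R)$. It is bounded by $\|f\|$ and tends pointwise to $f$. For $u\in\mathcal H_\varepsilon$ of finite energy, Green's formula gives
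$$\int_{C_j(R)}\langle du,dh_\varepsilon f\rangle=\int_{B_j}\big\langle u(x,R),\,\pi_\varepsilon(\exp P_jx)\,b(T_\varepsilon)f\big\rangle\,dx. \tag{5.4}$$
There is no term at infinity, because maps vanishing for large $y$ are dense in the form domain. In particular, $h_\varepsilon f$ has energy $v_j\langle b(T_\varepsilon)f,f\rangle$.

### The two variational bounds

**Lemma 5.2.** *For $f\in\mathcal D$ and $\eta>0$, there are $u_\varepsilon\in\mathcal H_\varepsilon$ with $\|u_\varepsilon-\iota f\|\to0$ and $\limsup\mathcal E_\varepsilon(u_\varepsilon)\le\mathcal E(f)+\eta$.*

*Proof.* Take $u_\varepsilon=\pi_\varepsilon(\Psi)f$. If $n\le3$, choose $R$ so that $\Psi=\exp P_jx$ on each $C_j(R)$, and replace $u_\varepsilon$ there by $h_\varepsilon f$. The boundary values agree. Dominated convergence gives $\|u_\varepsilon-\iota f\|\to0$.

On the unmodified part, $\|du_\varepsilon\|=\|d\pi_\varepsilon(\Theta)f\|\le C\varepsilon|\Theta|$. So (5.1) and (5.3) give
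$$V\mathcal E_\varepsilon(u_\varepsilon)\to\int_{M_0}\|\theta f\|^2+\sum_jv_j\langle S_j^\rho f,f\rangle.$$
Take $\theta$ close to $\omega$, and note that $\int\|\omega f\|^2=\sum_i\|X_if\|^2$. ∎

**Lemma 5.3.** *If $\bar u_\varepsilon\rightharpoonup f$ weakly in $H$ along a sequence $\varepsilon\to0$, then $\liminf\mathcal E_\varepsilon(u_\varepsilon)\ge\mathcal E(f)$.*

*Proof.* We may assume the energies converge to a finite limit. Inequality (2.1) holds for $H$-valued maps, so $z_\varepsilon=(u_\varepsilon-\bar u_\varepsilon)/\varepsilon$ is bounded in $H^1_{\rm loc}(M;H)$. Pass to a weak limit $z$.

Equivariance gives
$$z_\varepsilon\circ q=\pi_\varepsilon(q)z_\varepsilon+\varepsilon^{-1}(\pi_\varepsilon(q)-1)\bar u_\varepsilon.$$
Pairing with $f'\in\mathcal D$ and using (5.1), we get
$$\langle z\circ q,f'\rangle=\langle z,f'\rangle-\langle f,\mathrm{pr}(q)f'\rangle. \tag{5.5}$$
Hence $\beta=dz$ descends to $M_0$. For compact $\Omega\subset M_0$, weak lower semicontinuity gives
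$$\int_\Omega\|\beta\|^2\le\liminf\varepsilon^{-2}\int_\Omega\|du_\varepsilon\|^2. \tag{5.6}$$
In particular $\beta\in L^2$.

By (5.5), the scalar $L^2$ form $\langle\beta,f'\rangle+\sum_i\langle f,X_if'\rangle\omega_i$ is exact on $M_0$. It is therefore orthogonal to each $\omega_i$. With $\beta_i=\int_{M_0}(\beta,\omega_i)\in H$, this says $\langle\beta_i,f'\rangle=-\langle f,X_if'\rangle$. So $X_if=\beta_i$, and Bessel's inequality gives
$$\sum_i\|X_if\|^2\le\int_{M_0}\|\beta\|^2. \tag{5.7}$$
This finishes the proof if $n\ge4$.

Let $n\le3$ and fix $R$. The trace inequality gives $u_\varepsilon(\cdot,R)-\bar u_\varepsilon\to0$ in $L^2(B_j;H)$. Integrate the inequality
$$\|du_\varepsilon\|^2\ge2\langle du_\varepsilon,dh_\varepsilon f'\rangle-\|dh_\varepsilon f'\|^2$$
over $C_j(R)$. By (5.3) and (5.4),
$$\liminf\varepsilon^{-2}\int_{C_j(R)}\|du_\varepsilon\|^2\ge v_j\big(2\langle f,S_j^\rho f'\rangle-\langle f',S_j^\rho f'\rangle\big).$$
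Since $\mathcal D$ is an operator core, the supremum of the right side over $f'\in\mathcal D$ is $v_j\|S_j^{\rho/2}f\|^2$. Add these bounds to (5.6) for the complement of the sets $C_j(R)$. Then let $R\to\infty$ and use (5.7). ∎

### Proof of Proposition 5.1

For $\tau>0$,
$$-\langle(\tau+L_\varepsilon)^{-1}\iota f,\iota f\rangle=\min_u\big\{\mathcal E_\varepsilon(u)+\tau\|u\|^2-2\langle\bar u,f\rangle\big\}.$$
The minimizers satisfy $\|\bar u\|\le\|u\|\le\|f\|/\tau$. Lemmas 5.2 and 5.3 and the core property show that these minima converge to
$$\min_{f'}\{\mathcal E(f')+\tau\|f'\|^2-2\langle f',f\rangle\}=-\langle(\tau+L)^{-1}f,f\rangle.$$
Convergence of Stieltjes transforms implies weak convergence of the spectral measures. Therefore
$$\langle e^{-L_\varepsilon}\iota f,\iota f\rangle\to\langle e^{-L}f,f\rangle.$$

It remains to compute the left side. Identify $(\mathfrak g,*_\varepsilon)$ with $N$. Elements of $\mathcal H_\varepsilon$ are then functions on $M\times N$ invariant under $(z,x)\mapsto(qz,xq^{-1})$. If $\Omega$ is a fundamental domain for $N/Q$, then $F\times N$ and $M\times\Omega$ are both fundamental domains for this action.

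Thus $\mathcal H_\varepsilon\cong L^2(M)\otimes L^2(\Omega)$. Under this isometry $L_\varepsilon=t\Delta\otimes1$, and $\iota f$ becomes $\sum_qf(xq)\,q\chi$. Hence
$$\langle e^{-L_\varepsilon}\iota f,\iota f\rangle=\int_\Omega\sum_{q,q'}f(xq)f(xq')\,k_t(q^{-1}q')\,dx=\sum_qk_t(q)\langle\pi_\varepsilon(q)f,f\rangle.\qquad∎$$

## 6. Proof of Theorem B

### The local limit theorem

Let $Q$ be torsion-free nilpotent. Put $\varepsilon=t^{-1/2}$ and $A(t)=k_t(e)/J(\varepsilon)$. We show that $A(t)\to\kappa(0)>0$.

Take $0\le f\in C_c(\mathfrak g)$ with $\int f=1$, and put
$$\gamma_\varepsilon(y)=\int f(x*_\varepsilon y)f(x)\,dx.$$
These nonnegative functions have integral one, are supported in a common compact set, and converge uniformly as $\varepsilon\to0$.

Apply $\delta_\varepsilon$ to a tiling of $N$ by $Q$-translates of a bounded fundamental domain. The resulting tiles have volume $J(\varepsilon)$, and those meeting a fixed compact set have diameters tending to zero. Hence
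$$J(\varepsilon)\sum_q\gamma_\varepsilon(\delta_\varepsilon q)\to1.$$
By Proposition 5.1, the average of $k_t(q)/J(\varepsilon)$ with weights $\gamma_\varepsilon(\delta_\varepsilon q)$ therefore tends to
$$I(f):=\langle e^{-L}f,f\rangle>0.$$

Fix $\eta\in(0,1)$. The maps $\delta_{\varepsilon/\eta}\delta_\varepsilon^{-1}$ stay bounded as $\varepsilon\to0$. So if $f$ is supported close enough to $0$, every $q$ contributing to this average satisfies $\|\delta_{\varepsilon/\eta}q\|\le1$ for small $\varepsilon$. Proposition 4.2 then gives $\ell(q)\le C\eta\sqrt t$. Averaging (2.5), we obtain
$$A(t)-C_1\eta^2A(t/2)-o(1)\le I(f)\le A(t)+o(1), \tag{6.1}$$
where $C_1$ is independent of $\eta$ and $f$.

First choose $\eta$ with $C_1\eta^2\le\frac12$. Then $A(t)\le C+\frac12A(t/2)$ for large $t$, so $A$ is bounded. Now (6.1) gives
$$(1-C_1\eta^2)\limsup A\le I(f)\le\liminf A.$$
Letting $\eta\to0$ shows that $A(t)$ has a finite positive limit. This limit equals $\lim I(f_k)$ for any sequence of such functions $f_k$ whose supports shrink to $0$.

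In particular, $e^{-L/2}f_k$ is bounded in $H$. Let $\kappa'$ be a weak limit point. Since $e^{-L/2}$ commutes with left convolution, $e^{-L/2}f=f*\kappa'$ for every $f\in C_c(\mathfrak g)$. It follows that
$$\langle e^{-L}f,f'\rangle=\iint f(x)f'(y)\,\kappa(x^{-1}y)\,dx\,dy,\qquad\kappa(x)=\langle\kappa',\kappa'(x^{-1}\cdot)\rangle.$$
The function $\kappa$ is continuous, so $I(f_k)\to\kappa(0)$. We have proved
$$k_t(e)\sim\kappa(0)\,J(t^{-1/2}),\qquad\kappa(0)>0. \tag{6.2}$$

### From heat to geodesics

Recall that $k_t(e)=\int e^{-t\lambda}d\sigma$. We have $s(\lambda)\ge\lambda/(n-1)$. For any $\eta>0$, we also have $s(\lambda)\le(1+\eta)\lambda/(n-1)$ near $0$. So (3.2) gives, for some $c_\eta>0$,
$$k_{(1+\eta)t/(n-1)}(e)-e^{-c_\eta t}\le V\alpha(t)\le k_{t/(n-1)}(e). \tag{6.3}$$
Insert (6.2) and let $\eta\to0$. This yields
$$\alpha(t)\sim\frac{\kappa(0)}V\,J\Big(\sqrt{\tfrac{n-1}t}\Big)\sim c\,t^{-D/2}(\log t)^{-D'/2}.$$

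### Other amenable groups

Suppose $Q$ is not virtually nilpotent, and fix $A>0$. By Gromov's theorem in the form of [DW], word balls of radius $r$ have at least $r^{2A}$ elements for all large $r$.

The function $\ell$ is bounded by a multiple of word length, and $\sum_qk_t(q)\le1$. So for fixed $\eta>0$ and large $t$, some $q$ satisfies $\ell(q)\le\eta\sqrt t$ and $k_t(q)\le Ct^{-A}$. By (2.5),
$$k_t(e)\le C't^{-A}+\eta^2k_{t/2}(e).$$
Taking $2^A\eta^2\le\frac12$ shows that $t^Ak_t(e)$ is bounded. Inequality (6.3) did not use nilpotence, so $\alpha(t)=O(t^{-A})$. ∎

### The punctured torus

In Example 3, $V=2\pi$ and the cusp maps to a generator $\exp Z$ of the centre. By conformal invariance, $\omega_1,\omega_2$ are the coordinate forms on the conformally equivalent flat torus of area one. Their period matrix has determinant $\pm1$. Thus $[X_1,X_2]=\pm Z$, the basis $X_1,X_2,Z$ has volume one, and
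$$L=V^{-1}(-X_1^2-X_2^2+|Z|).$$
At central frequency $\xi$, the operator $-X_1^2-X_2^2$ is the Landau Hamiltonian. Its eigenvalues are $(2k+1)|\xi|$ for $k\ge0$, each with density $|\xi|/2\pi$. Therefore
$$\kappa(0)=\frac1{4\pi^2}\int_{\mathbb R}|\xi|\sum_{k\ge0}e^{-(2k+2)|\xi|/V}d\xi=\frac{V^2}{48},\qquad c=\frac V{48}=\frac\pi{24}.$$
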